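\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\AC}{\mathrm{AC}^0}
\newcommand{\ACC}{\mathrm{ACC}^0}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ResQ}{\Res(\mathrm{lin}_{\mathbb Q})}
\newcommand{\MOD}{\operatorname{MOD}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\ans}[1]{\langle #1\rangle}

\title{Depth Reduction for $\ACC$-Frege:\\ Cutting Planes and Resolution over Polynomials}
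\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Yao--Beigel--Tarui theorem for proofs. Suppose a CNF has a size-$S$ constant-depth Frege refutation with gates counting modulo any fixed integer. After adding a variable for each conjunction of $\operatorname{polylog}S$ variables, it has a \emph{cutting planes} refutation of size quasipolynomial in $S$. The added variables do not depend on the proof.

For a prime modulus we obtain an equivalence. Up to quasipolynomial size, $\AC[p]$-Frege coincides with resolution over polynomials of polylogarithmic degree, and with $\Res(\oplus_p)$ on the extended formula. This yields a two-sided degree--size relation: a narrow CNF has quasipolynomial $\AC[p]$-Frege refutations if and only if it has a polylogarithmic-degree reduction to the weak pigeonhole principle.

The proof uses a Razborov--Smolensky approximation in which every error compresses the seed. A refutation thereby becomes a violation of the weak pigeonhole principle by simple predicates.
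\end{abstract}

\section{Introduction and main results}
Fix a modulus $m\ge2$ and a depth $\ell\ge1$. The lines of $\AC[m]$-Frege are constant-depth formulas with unbounded disjunctions and $\MOD_m$ gates, and $\ACC$-Frege is the union of these systems over $m$. Throughout, $F$ is an unsatisfiable CNF of width $w(F)$ in variables $x_1,\dots,x_n$, where $n\ge2$, and $S\ge\max\{n,4\}$. Hidden constants may depend on $m$ and $\ell$.

The \emph{degree-$d$ lift} $F^{(d)}$ adds to $F$ a variable $X_I$ for every $I\subseteq[n]$ with $2\le|I|\le d$, together with the defining clauses
\begin{equation}\label{eq:lift}
 \neg X_I\vee x_i\quad(i\in I),\qquad X_I\vee\bigvee_{i\in I}\neg x_i .
\end{equation}
A multilinear polynomial of degree at most $d$ is thus an affine form in the variables of $F^{(d)}$. The lift depends only on $F$ and $d$.

Write $\Res(\PC_r/\F)$ for resolution over polynomial equations of degree at most $r$ over a field $\F$ \cite{Kra18,Kha22}. For $r=1$ this is $\Res(\oplus_p)$ over $\F_p$, and $\ResQ$ over $\mathbb Q$ \cite{RT08}.

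\begin{theorem}[All moduli]\label{thm:cp}
There is a constant $C=C(m,\ell)$ with the following property. If $F$ has a depth-$\ell$ $\AC[m]$-Frege refutation of size at most $S$, and $d=\lceil(\log S)^C\rceil$, then $F^{(d)}$ has a cutting planes refutation of size at most $2^d$. The same bound holds in $\ResQ$.
\end{theorem}

So all of $\ACC$-Frege can be carried out with a single low-degree polynomial inequality per line. This is the counterpart for proofs of the theorem that an $\ACC$ function is determined by the value of one low-degree integer polynomial \cite{Yao90,BT94}.

For a prime modulus the simulation stays inside $\AC[p]$-Frege.

\begin{theorem}[Prime moduli]\label{thm:prime}
Let $p$ be prime, and let $F$ have a depth-$\ell$ $\AC[p]$-Frege refutation of size at most $S$. Then for some $r=O((\log S)^{\ell+c})$, with $c$ an absolute constant,
\begin{enumerate}[label=(\alph*),nosep]
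\item $F$ has a $\Res(\PC_r/\F_p)$ refutation of size $S^{O(r)}$;
\item $F^{(r)}$ has a $\Res(\oplus_p)$ refutation of size $S^{O(r)}$.
\end{enumerate}
\end{theorem}

The converse simulations are routine (Fact~\ref{fact:converse}), so the three systems are quasipolynomially equivalent. Their common complexity is measured by a degree. Let $\C_D$ be the space of polynomials derivable from $F$ in polynomial calculus (PC) over $\F_p$ in degree $D$. Call a multilinear polynomial over $\F_p$ a \emph{predicate} if its values on $\{0,1\}^n$ lie in $\{0,1\}$.

\begin{definition}\label{def:pd}
The \emph{pigeonhole degree} $\pd_p(F)$ is the least $d\ge2$ for which there are an integer $1\le M\le2^d$ and predicates $E_{ij}$ ($i\in[2M]$, $j\in[M]$) of degree at most $d$ such that, for all $j$ and all $i\ne i'$,
\begin{equation}\label{eq:pd}
 E_{i1}+\dots+E_{iM}-1\in\C_{2d},\qquad E_{ij}E_{i'j}\in\C_{2d}.
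\end{equation}
\end{definition}

\begin{theorem}[Two-sided degree--size relation]\label{thm:pd}
Let $d=\pd_p(F)$.
\begin{enumerate}[label=(\alph*),nosep]
\item If $F$ has a depth-$\ell$ $\AC[p]$-Frege refutation of size at most $S$, then $d\le w(F)+O((\log S)^{\ell+2})$.
\item $F$ has an $\AC[p]$-Frege refutation of depth $O(1)$ and size $n^{d^{O(1)}}$.
\end{enumerate}
\end{theorem}

The starting point of this work is Pang's degree--size relation \cite{Pan26}. Building on Braun's lower bound for $\Res(\oplus_2)$ \cite{Bra26}, Pang showed that for constant-width CNFs linear PC degree forces exponential size in $\Res(\PC_r/\F_p)$ for constant $r$. He also showed that PC degree close to $n/2$ forces superpolynomial size in $\AC[p]$-Frege. Conneryd \cite{Con26} verified the depth-two case of this condition for random CNFs of growing width. Theorem~\ref{thm:prime} says that the first of these systems becomes the second as soon as $r$ is polylogarithmic. Theorem~\ref{thm:pd} replaces the sufficient condition by one that, on the quasipolynomial scale, is also necessary.

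The earlier depth reductions for proofs that we know of treat a single prime. Buss et al.\ \cite{BIKPRS96} reduced $\AC[p]$-Frege to Nullstellensatz with extension axioms that depend on the proof. Maciel and Pitassi \cite{MP98} simulated $\AC[p^a]$-Frege by proofs whose formulas are thresholds of modular gates of small conjunctions. Closest to Theorem~\ref{thm:prime} is the work of Buss, Ko{\l}odziejczyk and Zdanowski \cite{BKZ15}, who used weak pigeonhole principles to formalize the first half of Toda's theorem \cite{Tod91}. They collapsed $\AC[p]$-Frege to lines that are disjunctions of \emph{unbounded conjunctions} of low-degree equations, and went one level lower at the price of additional pigeonhole axioms. Theorem~\ref{thm:prime} needs neither the conjunctions nor the axioms.

Our results are simulations and characterizations. We prove no unconditional size lower bound.

\paragraph{Proof overview.}
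Arrange the arguments of each disjunction on a binary tree, and approximate an OR of two subtrees by
\[
 g_u=g_{u0}+\alpha\,g_{u1},
\]
where $\alpha$ is a random element of a large finite field and ``true'' means ``nonzero''. The only possible error is $g_u=0\ne g_{u1}$, and then $\alpha=-g_{u0}/g_{u1}$. So the location of an error determines one coordinate of the seed from the others. This description never mentions the true value of any gate, only approximators. Since $F$ has a refutation, the clauses of $F$ imply that every seed makes an error. We obtain an injection of the seeds into a set of half the size.

For a prime modulus this injection is defined by low-degree predicates, and the known short proofs of the weak pigeonhole principle refute it. For a composite modulus it is defined by a constant number of layers of divisibility tests. We refute it by exact counting, in a game where a Prover asks for the values of polylogarithmically many integer polynomials. Modulus amplification removes the layers from the game one at a time. The resulting strategy is a shallow branching proof, which cutting planes can simulate.
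\smallskip

Sections~\ref{sec:search} and~\ref{sec:approx} construct the injection. Section~\ref{sec:game} studies the game, and Section~\ref{sec:cp} proves Theorem~\ref{thm:cp}. Section~\ref{sec:prime} proves Theorems~\ref{thm:prime} and~\ref{thm:pd}. Applications and open problems follow in Sections~\ref{sec:app} and~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}
Logarithms are binary. For a statement $\varphi$, we write $[\varphi]\in\{0,1\}$ for its truth value. Clauses of $F$ are nonempty and contain each variable at most once.

\paragraph{Frege.}
Formulas use $\neg$, unbounded $\vee$, and gates $\MOD_{m,a}$, which are true when the number of true arguments is $a$ modulo $m$. A \emph{gate} is a formula whose top connective is $\vee$ or $\MOD$. Depth counts only gates, and size counts symbols. A refutation ends with the empty disjunction. We use the rules of \cite[Definition~8.1]{Pan26} with $m$ in place of $p$: excluded middle, weakening, cut, merging and unmerging of disjunctions, and the usual recursive axioms for $\MOD$.

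Only one property of these rules matters. A $0/1$ labelling of formulas is \emph{correct at $A$} if $A$ is a variable, or if the top connective of $A$ maps the labels of its arguments to the label of $A$.
\begin{quote}
\emph{Locality.} Every inference or logical axiom has a set $T$ of $O(1)$ subformulas, containing its premises and conclusion, such that any labelling that is correct on $T$ and makes the premises true makes the conclusion true.
\end{quote}
One takes for $T$ the premises, the conclusion, and the formulas whose top connectives are displayed in the rule.

\paragraph{Resolution over polynomials.}
A line of $\Res(\PC_r/\F)$ is a disjunction of equations $f=0$ with $\deg f\le r$. A clause is written $\bigvee_l(1-l=0)$, where the literal $\neg x_i$ is read as $1-x_i$. The axioms are $0=0$ and $(x_i=0)\vee(x_i-1=0)$. One may weaken, contract, delete a false constant equation, replace a disjunct $f=0$ by $fg=0$, and infer $A\vee B\vee(af+bg=0)$ from $A\vee(f=0)$ and $B\vee(g=0)$. Size is the number of lines.

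\begin{fact}\label{fact:converse}
A size-$s$ $\Res(\PC_r/\F_p)$ refutation of $F$, or a size-$s$ $\Res(\oplus_p)$ refutation of $F^{(r)}$, yields an $\AC[p]$-Frege refutation of $F$ of depth $O(1)$ and size $(sn^r)^{O(1)}$.
\end{fact}
This is standard. Once weakenings are removed, only $O(sn)$ distinct equations remain. Each is a $\MOD_p$ gate over $n^{O(r)}$ conjunctions, and sums and products of such equations have polynomial-size constant-depth derivations (cf.\ \cite{BIKPRS96}).

In PC \cite{CEI96}, the axioms are $x_i^2-x_i$ and $Q_J=\prod_{l\in J}(1-l)$ for $J\in F$. Every element of $\C_D$ has a derivation with $n^{O(D)}$ lines. The space $\C_D$ contains all polynomials of degree at most $D$ that vanish on the cube. It contains $fg$ whenever $f\in\C_D$ and $\deg f+\deg g\le D$.

\paragraph{Cutting planes.}
Lines are inequalities $Q\ge0$ with $Q$ an integer affine form. The axioms are $0\le X\le1$ for each variable and $\sum_{l\in J}l\ge1$ for each clause $J$. One may take a nonnegative integer combination of two lines. One may also \emph{divide}: from $cQ+b\ge0$, with $c\ge1$ and $b$ integers, infer $Q+\lfloor b/c\rfloor\ge0$. A refutation ends with $-1\ge0$, and its size is its total length in bits.

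\paragraph{The weak pigeonhole principle.}
The formula $\mathrm{PHP}^{2M}_M$ has the clauses $\bigvee_{j\in[M]}y_{ij}$ and $\neg y_{ij}\vee\neg y_{i'j}$ for distinct $i,i'\in[2M]$. Maciel, Pitassi and Woods gave quasipolynomial-size refutations of it in resolution over terms of polylogarithmic width. Introducing a variable for each term, as in \cite{AB04}, puts their theorem in the following form.

\begin{theorem}[\cite{MPW02}]\label{thm:mpw}
There is an absolute constant $c_0\ge1$ such that, for $\kappa=\lceil\log4M\rceil^{c_0}$, resolution refutes in $2^\kappa$ steps the formula consisting of $\mathrm{PHP}^{2M}_M$ and the clauses defining a new variable for each conjunction of at most $\kappa$ literals.
\end{theorem}

\section{Combinatorial tool: searching a proof}\label{sec:search}
Fix a depth-$\ell$ refutation $\Pi=(L_1,\dots,L_s)$ of $F$, of size at most $S$ and with distinct lines. Put $k=\lceil\log2S\rceil$. Give the subformulas of $\Pi$ and the formulas $\neg L_j$ distinct \emph{names} in $\{0,1\}^k$, so that the names of $\neg L_1,\dots,\neg L_s$ increase lexicographically. Add one further gate $A_*=\bigvee_j\neg L_j$, of depth at most $\ell+1$.

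Introduce a Boolean variable $z_A$ for each of these formulas. For each gate $A$ and each $u\in\{0,1\}^{\le k}$ introduce a variable $z_{A,u}$, ranging over $\{0,1\}$ for a disjunction and over $\Z_m$ for a modular gate. It stands for the OR, or the sum, of the arguments of $A$ whose names begin with $u$. The \emph{gate constraints} are as follows.
\begin{enumerate}[label=(G\arabic*)]
\item $z_{x_i}=x_i$ and $z_{\neg B}=1-z_B$. For a disjunction, $z_A=z_{A,\emptyset}$. For a $\MOD_{m,a}$ gate, $z_A=[z_{A,\emptyset}=a]$.
\item If $|u|=k$, then $z_{A,u}=c_{A,B}\,z_B$, where $B$ has name $u$ and occurs $c_{A,B}$ times among the arguments of $A$. For a disjunction $c_{A,B}\in\{0,1\}$. If $u$ is not a name, then $z_{A,u}=0$.
\item If $|u|<k$ and $A$ is modular, then $z_{A,u}=z_{A,u0}+z_{A,u1}$.
\item If $|u|<k$ and $A$ is a disjunction, then $z_{A,u}=z_{A,u0}\vee z_{A,u1}$.
\end{enumerate}

A \emph{search tree} has two kinds of inner nodes. A variable node branches on the value of a $z$-variable. A clause node branches on the literals of a clause of $F$, each branch recording that its literal is true. Every leaf is labelled with a gate constraint violated by the values recorded on its branch. The next lemma is a form of the Pudl\'ak--Buss game \cite{PB95}.

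\begin{lemma}\label{lem:tree}
There is a search tree $\mathcal T$ of depth $O(k)$ with at most one clause node on each branch.
\end{lemma}

\begin{proof}
We stop as soon as a constraint is violated, so we may assume that every constraint we inspect holds. We use two subroutines, each making $O(k)$ queries.

\emph{Climbing.} Let $B$ be an argument of a disjunction $A$, and let $u$ be a prefix of its name. Inspecting (G2) and (G4) along the path from the name of $B$ to $u$ ensures that $z_B\le z_{A,u}$.

\emph{Checking a set $T$ of $O(1)$ formulas.} Query $z_A$ for $A\in T$, $z_B$ for $\neg B\in T$, and $z_{A,\emptyset}$ for the gates $A\in T$. Let $\Lambda$ be the set of labellings that agree with these values $z_A$ and $z_B$. Once the values $z_{A,u}$ are known for all gates $A\in T$, call $u$ \emph{good} if a single labelling in $\Lambda$ gives each of them its intended meaning.

Suppose $u$ is not good and $|u|<k$. Query the values at $u0$ and $u1$. If both strings were good, their labellings could be combined, since they matter on disjoint sets of names. By (G3) and (G4), $u$ would then be good. So if $\emptyset$ is not good, we can descend to a string of length $k$ that is not good. Querying the formula with that name, if there is one, exposes a violation of (G2). Hence we may assume that $\emptyset$ is good. By (G1), the values $z_A$ for $A\in T$ then extend to a labelling that is correct on $T$.

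\emph{The search.} Checking $\{L_s\}$ gives $z_{L_s}=0$, because $L_s$ is the empty disjunction. So $z_{\neg L_s}=1$, and climbing gives $z_{A_*,\emptyset}=1$. Descend the tree of $A_*$, moving from $u$ to $u0$ if $z_{A_*,u0}=1$ and to $u1$ otherwise. By (G4) and (G2) we reach the name of some $\neg L_j$ with $z_{L_j}=0$. Every smaller name has a prefix $u$ with $z_{A_*,u}=0$. Climbing therefore gives $z_{L_i}=1$ for each premise $L_i$ of $L_j$.

If $L_j$ is a logical axiom or is inferred, check its set $T$. By locality this must expose a violation. If $L_j$ is a clause of $F$, use a clause node to obtain a true literal. Inspecting (G1) and climbing from that literal contradicts $z_{L_j}=0$.
\end{proof}

\section{Approximating a proof}\label{sec:approx}
Fix a prime $p$, and put $e=2k+1$ and $q=p^e$. A \emph{seed} is an array
\[
 \sigma=(\alpha_{h,i})\in\Omega=\F_q^{[\ell+1]\times[k]} .
\]
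Given $\sigma$ and $x\in\{0,1\}^n$, we assign values $z^\sigma(x)$ to the $z$-variables by induction on formulas. For a disjunction $A$ of depth $h$, define $g_{A,u}\in\F_q$ as follows. If $|u|=k$, it is the right-hand side of (G2). If $|u|<k$, then
\begin{equation}\label{eq:hash}
 g_{A,u}=g_{A,u0}+\alpha_{h,|u|+1}\,g_{A,u1}.
\end{equation}
Set
\begin{equation}\label{eq:nonzero}
 z_{A,u}=[g_{A,u}\ne0].
\end{equation}
All other variables are defined by (G1)--(G3). This is a short-seed version of the approximation of Razborov and Smolensky \cite{Raz87,Smo87}.

Call $(A,u)$ a \emph{site} if $A$ is a disjunction and $|u|<k$. The seed \emph{errs} at this site if $z_{A,u1}=1$ and $z_{A,u}=0$. The \emph{hole} of $(\sigma,A,u)$ is the triple $(\sigma^-,A,u)$, where $\sigma^-$ is $\sigma$ with the coordinate used in \eqref{eq:hash} erased. Let $\mathcal H$ be the set of holes. Recovering a coordinate from a root, as we do next, is the idea of the coding proof of the Schwartz--Zippel lemma by Atserias and Tzameret \cite{AT25}.

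\begin{lemma}[Errors compress the seed]\label{lem:compress}
We have $|\Omega|\ge2|\mathcal H|$. Moreover, for every $x$:
\begin{enumerate}[label=(\alph*),nosep]
\item $z^\sigma(x)$ satisfies \textup{(G1)--(G3)}, and it violates \textup{(G4)} only at sites where $\sigma$ errs;
\item two distinct seeds with the same hole at a site do not both err there.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $4^k\le q/2$ sites, and each has $|\Omega|/q$ holes.

Constraints (G1)--(G3) hold by construction. If $g_{A,u1}=0$, then $g_{A,u}=g_{A,u0}$ and (G4) holds. If $g_{A,u1}\ne0$, then (G4) fails only when $g_{A,u}=0$. This proves (a).

The values $g_{A,u0}$ and $g_{A,u1}$ depend only on the coordinates $\alpha_{h',i}$ with $h'<h$, or with $h'=h$ and $i>|u|+1$. So they agree for the two seeds in (b). An error forces $\alpha_{h,|u|+1}=-g_{A,u0}/g_{A,u1}$, which holds for at most one of them.
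\end{proof}

\section{The polynomial game}\label{sec:game}
In this section polynomials in Boolean variables are multilinear with integer coefficients, and products are reduced by $y^2=y$. Let $\|P\|$ be the sum of the absolute values of the coefficients of $P$, so that $\|PQ\|\le\|P\|\|Q\|$. Call $P$ \emph{$d$-small} if $\deg P\le d$ and $\|P\|\le2^d$. We always take $d\ge2$.

Besides $x_1,\dots,x_n$, we allow \emph{layers} $Y_1,\dots,Y_t$ of further Boolean variables. Each layer $Y_i$ has a prime power $\pi_i$. Each $y\in Y_i$ has a \emph{defining polynomial} $G_y$ in $x$ and the earlier layers, and is meant to equal $[\pi_i\mid G_y]$.

In each round of the game, the Prover names a polynomial $P$ and the Adversary answers with an integer $\ans P$ of absolute value at most $\|P\|$. Repeated questions get the same answer. The Prover wins when the answers violate one of these rules.
\begin{enumerate}[label=(R\arabic*)]
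\item $\ans1=1$ and $\ans{P+Q}=\ans P+\ans Q$.
\item $\ans y\in\{0,1\}$ for every variable, and $\ans{y_1\cdots y_j}=\ans{y_1}\cdots\ans{y_j}$ for every monomial.
\item $\ans{\sum_{l\in J}l}\ge1$ for every clause $J\in F$.
\item $\ans y=[\pi_i\mid\ans{G_y}]$ for every $y\in Y_i$.
\end{enumerate}
A strategy has \emph{cost} $d$ if it always wins within $d$ rounds using $d$-small questions. The Prover can \emph{enforce} a statement about some answers at cost $d$ if, whenever the statement is false, he can go on to win at cost $d$.

His basic move is \emph{halving}. Given a sum over an index set $I$, write $P_J$ for its subsum over $J\subseteq I$. The Prover splits $I$ into two nearly equal parts, asks for both subsums, and continues with one of them. Consider a property of the answers that, by (R1), passes from a set to one of its two parts. Halving carries such a property from $I$ to a single index in $O(\log|I|)$ rounds, unless the Prover wins first. Examples are $\ans{P_J}<c|J|$ and $\ans{P_J}>c|J|$, for a fixed $c$.

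\begin{lemma}[Evaluation]\label{lem:eval}
Let $\Psi\in\mathbb Q[s_1,\dots,s_j]$ take integer values on $\Z^j$, where $j\le d$ and $\deg\Psi\le d$. Suppose that for some integer $1\le a\le2^d$, the polynomial $a\Psi$ has integer coefficients with absolute values summing to at most $2^d$. If $P_1,\dots,P_j$ are $d$-small, then $\Psi(P_1,\dots,P_j)$ is a $d^{O(1)}$-small integer polynomial, and the Prover can enforce
\[
 \ans{\Psi(P_1,\dots,P_j)}=\Psi(\ans{P_1},\dots,\ans{P_j})
\]
at cost $d^{O(1)}$.
\end{lemma}

\begin{proof}
An integer-valued function on the cube has integer multilinear coefficients, and smallness follows from submultiplicativity of the norm. Since $\ans0=0$, rule (R1) gives $\ans{-P}=-\ans P$.

First suppose $\ans{PQ}\ne\ans P\ans Q$. Write $P$ as a sum of $\|P\|$ signed monomials, and halve with the property $\ans{P_JQ}\ne\ans{P_J}\ans Q$. This finds a monomial $\mu$ with $\ans{\mu Q}\ne\ans\mu\ans Q$. Halving $Q$ in the same way finds a monomial $\mu'$ with $\ans{\mu\mu'}\ne\ans\mu\ans{\mu'}$. Asking for the variables of $\mu$ and $\mu'$ now exposes a violation of (R1) or (R2). So products can be enforced.

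If $\Psi$ has integer coefficients and the equality fails, halving finds a single monomial of $\Psi$ for which it fails. The Prover asks for the partial products of that monomial and wins by the previous paragraph. In general, apply this case to $a\Psi$, and to the polynomial $as$ at $s=\Psi(P_1,\dots,P_j)$.
\end{proof}

The next lemma uses the modulus amplification of \cite{Tod91,Yao90,BT94}. Its point is that the decoded answers again obey the rules of the game, so the construction can be repeated with a different prime.

\begin{lemma}[Removing a layer]\label{lem:layer}
Suppose all defining polynomials are $d$-small, and the Prover has a strategy of cost $d$ with layers $Y_1,\dots,Y_t$. Then he has a strategy of cost $d^{O(1)}$ with layers $Y_1,\dots,Y_{t-1}$. The exponent depends only on $\pi_t$.
\end{lemma}

\begin{proof}
Let $\pi=\pi_t$ be a power of the prime $p$, and put $b=d+3$. For every integer $s$,
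\[
 \binom{s-1}{\pi-1}\equiv[\pi\mid s]\pmod p .
\]
Indeed, this is clear for $1\le s\le\pi$, and the left side has period $\pi$ modulo $p$ because $(1+X)^\pi\equiv1+X^\pi$. Next, the polynomial
\[
 \Theta(s)=\sum_{i=b}^{2b-1}\binom{2b-1}{i}s^i(1-s)^{2b-1-i}
\]
is divisible by $s^b$, and $1-\Theta(s)$ is divisible by $(1-s)^b$. Therefore $\Phi(s)=\Theta\bigl(\binom{s-1}{\pi-1}\bigr)$ is integer-valued, has degree $O(d)$, and satisfies
\begin{equation}\label{eq:amplify}
 \Phi(s)\equiv[\pi\mid s]\pmod{p^b}\qquad(s\in\Z).
\end{equation}

Let $P^*$ be obtained from the multilinear polynomial $P$ by substituting $\Phi(G_y)$ for every $y\in Y_t$. The map $P\mapsto P^*$ is additive and fixes polynomials without variables from $Y_t$. It sends $d$-small polynomials to $d^{O(1)}$-small ones. When the given strategy asks for $P$, the Prover asks for $P^*$. He reports to the strategy the residue
\[
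 \ans P'\equiv\ans{P^*}\pmod{p^b},\qquad -p^b/2<\ans P'\le p^b/2 .
\]

\emph{Monomials.} Put $\beta(y)=[\pi\mid\ans{G_y}]$ for $y\in Y_t$, and $\beta(y)=\ans y$ for the other variables. For a monomial $\mu$ of degree at most $d$, the Prover can enforce
\begin{equation}\label{eq:monomial}
 \ans\mu'=\prod_{y\in\mu}\beta(y)\in\{0,1\}
\end{equation}
at cost $d^{O(1)}$. To do so, apply Lemma~\ref{lem:eval}, with parameter $O(d^2)$, to the product with a factor $\Phi(s_y)$ for each variable of $\mu$ in $Y_t$ and a factor $s_y$ for each other variable. Then use \eqref{eq:amplify} and (R2).

\emph{The reported answers are legal.} Suppose $|\ans P'|>\|P\|$. Write $P$ as a sum of $\|P\|$ signed monomials. Consider the property that the distance from $\ans{P_J^*}$ to $p^b\Z$ exceeds $|J|$. By the triangle inequality it passes to one half of $J$. Halving thus finds a monomial that contradicts \eqref{eq:monomial}, and the Prover wins.

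\emph{The end of the play.} We may now assume that the reported answers violate a rule. If $P$ has no variables from $Y_t$, then $\ans P'=\ans P$, because $\|P\|<p^b/2$. So a reported violation of $\ans1=1$, of (R3), or of (R4) in an earlier layer is an actual violation. If $\ans{P+Q}'-\ans P'-\ans Q'$ is nonzero, then it is nonzero modulo $p^b$, since its absolute value is at most $3\cdot2^d$. The answers for $P^*$, $Q^*$ and $P^*+Q^*$ then violate (R1). Finally, a reported violation of (R2), or of (R4) in $Y_t$, contradicts one of at most $d+1$ instances of \eqref{eq:monomial}.
\end{proof}

\begin{proposition}\label{prop:game}
If $F$ has a depth-$\ell$ $\AC[m]$-Frege refutation of size at most $S$, then the Prover has a strategy of cost $(\log S)^{O(1)}$ in the game with no layers.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:layer}, it suffices to win at cost $k^{O(1)}$ using $O(1)$ layers whose prime powers are at most $m$ and whose defining polynomials are $k^{O(1)}$-small.

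\emph{The layers.} Let $\mathcal P$ be the set of maximal prime powers dividing $m$. Take one layer for each pair $(h,\pi)$ with $h\in[\ell+1]$ and $\pi\in\mathcal P\cup\{2\}$, in order of increasing $h$. Write $y_{h,\pi}(G)$ for the variable of that layer with defining polynomial $G$. There is just one such variable for each $G$ used below.

Apply Section~\ref{sec:approx} with $p=2$. Identify $\F_q$ with $\F_2^e$ using a basis that starts with $1$. Let $M_\alpha$ be the matrix of multiplication by $\alpha$, viewed as an integer matrix with entries $0$ and $1$. For each seed $\sigma$ we define polynomials by induction on formulas, omitting $\sigma$ from the notation. Put $Z_{x_i}=x_i$ and $Z_{\neg B}=1-Z_B$. If $A$ is a $\MOD_{m,a}$ gate of depth $h$, put
\[
 G_{A,u}=\sum_Bc_{A,B}Z_B,\qquad Z_A=\prod_{\pi\in\mathcal P}y_{h,\pi}(G_{A,\emptyset}-a),
\]
where $B$ ranges over the arguments whose names begin with $u$. If $A$ is a disjunction of depth $h$, then $G_{A,u}$ is a vector of $e$ polynomials. For $|u|=k$ it is $(Z_B,0,\dots,0)$ if $u$ names an argument $B$ of $A$, and zero otherwise. For shorter $u$, put $G_{A,u}=G_{A,u0}+M_{\alpha_{h,|u|+1}}G_{A,u1}$. Set
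\[
 Z_{A,u}=1-\prod_{i=1}^ey_{h,2}\bigl((G_{A,u})_i\bigr),\qquad Z_A=Z_{A,\emptyset}.
\]
Each $Z$ is a monomial of degree $O(k)$, or one minus such a monomial. So the defining polynomials have degree $O(k)$ and norm $O((e+1)^k)$. Finally, put
\[
 E_{\sigma,A,u}=Z_{A,u1}(1-Z_{A,u}),\qquad W=\sum_{\sigma\in\Omega}\ \sum_{\text{sites }(A,u)}E_{\sigma,A,u}.
\]
All subsums of $W$ are $O(k^2)$-small.

\emph{Reading the answers.} For a given seed, interpret $z_A$ as $\ans{Z_A}$. For a modular gate, interpret $z_{A,u}$ as $\ans{G_{A,u}}$ modulo $m$. For a disjunction, interpret $z_{A,u}$ as $\ans{Z_{A,u}}$, and $g_{A,u}\in\F_q$ as the vector of answers for $G_{A,u}$, reduced modulo $2$. Interpret $x_i$ as $\ans{x_i}$. By Lemma~\ref{lem:eval}, (R2), (R4) and the Chinese remainder theorem, the Prover can enforce each of the following at cost $k^{O(1)}$:
\begin{itemize}[nosep]
\item any given $\ans Z$ lies in $\{0,1\}$;
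\item any given instance of (G1)--(G3), \eqref{eq:hash} or \eqref{eq:nonzero} holds;
\item $\ans{E_{\sigma,A,u}}=z_{A,u1}(1-z_{A,u})\in\{0,1\}$.
\end{itemize}
By halving, he can then enforce that any given subsum of $W$ has a nonnegative answer. He begins by asking for $W$.

\emph{Case 1: $\ans W<|\Omega|$.} Halving over seeds finds a seed $\sigma$ whose subsum $W_\sigma$ has $\ans{W_\sigma}\le0$. The Prover follows the tree $\mathcal T$ of Lemma~\ref{lem:tree}, reading the $z$-variables for this seed. At a clause node, (R3), halving and (R2) give him a true literal. He can enforce (G1)--(G3), so we may assume that the leaf violates (G4) at some site $(A,u)$. The proof of Lemma~\ref{lem:compress}(a) uses only \eqref{eq:hash} and \eqref{eq:nonzero} at this site, and gives $\ans{E_{\sigma,A,u}}=1$. Then the subsum $W_\sigma-E_{\sigma,A,u}$ has a negative answer, and the Prover wins.

\emph{Case 2: $\ans W\ge|\Omega|>|\mathcal H|$.} Group the terms of $W$ by their holes. Halving finds a hole whose subsum has answer at least $2$. Halving within it finds a term $E_{\sigma,A,u}$ with answer $1$. Halving the remaining terms finds another such term $E_{\sigma',A,u}$. The seeds $\sigma$ and $\sigma'$ differ only in the erased coordinate, where they have values $\alpha\ne\alpha'$. Since layer variables are indexed by their defining polynomials, $G_{A,u0}$ and $G_{A,u1}$ are the \emph{same} vectors of polynomials for both seeds. They therefore receive the same answers. Enforcing \eqref{eq:hash} and \eqref{eq:nonzero} gives
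\[
 g_{A,u0}+\alpha g_{A,u1}=0=g_{A,u0}+\alpha'g_{A,u1},\qquad g_{A,u1}\ne0 .
\]
This is impossible in $\F_q$, so the Prover wins again.
\end{proof}

\section{Simulation in cutting planes}\label{sec:cp}
A strategy in the game with no layers is essentially a shallow stabbing planes proof \cite{BFI18} for the lift. We convert it by the face-by-face argument of \cite{CCT87}, which was applied to branching proofs in \cite{DT20,FGI21}.

\begin{proof}[Proof of Theorem~\ref{thm:cp}]
Take the strategy of Proposition~\ref{prop:game}, of cost $d_0=(\log S)^{O(1)}$, and read its questions as affine forms in the variables of $F^{(d_0)}$. For a position of the game, let $\mathcal A$ consist of the axioms of $F^{(d_0)}$ and the equations $P=\ans P$ for the questions asked so far, each written as two inequalities. We refute $\mathcal A$ by backward induction on the position.

At a final position, $O(d_0)$ lines suffice. A violation of (R1) is a linear contradiction among at most three equations. A violation of (R2) contradicts a bound $0\le X\le1$ or a clause of \eqref{eq:lift}. A violation of (R3) contradicts a clause of $F$.

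Now suppose the next question is $P$. Fix an integer $v$ with $|v|\le\|P\|$, and put $U=P-v$. By induction, $\mathcal A\cup\{U\ge0,\,-U\ge0\}$ has a refutation, say with at most $N$ lines. We claim that $U\ge1$ follows from $\mathcal A\cup\{U\ge0\}$ in $O(N)$ lines.

Replace each line $Q\ge0$ by $Q+\lambda U\ge0$, for an integer $\lambda\ge0$ chosen as follows. The hypothesis $-U\ge0$ gets $\lambda=1$ and becomes trivial. The other hypotheses get $\lambda=0$. A combination of two lines gets the same combination of their values $\lambda$. Before a division by $c$, add a multiple of $U\ge0$ to make $\lambda$ divisible by $c$; the division then goes through. The last line becomes $\lambda U-1\ge0$. Adding $U\ge0$ once and dividing by $\lambda+1$ gives $U-1\ge0$, as claimed.

The bounds $-\|P\|\le P\le\|P\|$ have derivations with $O(2^{d_0})$ lines. Starting from the lower bound and applying the claim for $v=-\|P\|,\dots,\|P\|$, we contradict the upper bound.

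Each round multiplies the number of lines by $O(2^{d_0})$, so the whole refutation has $2^{O(d_0^2)}$ lines. If all coefficients and multipliers have at most $B$ bits before a round is processed, they have $O(NB+d_0)$ bits afterwards. The total size is therefore $2^{O(d_0^3)}\log n$.

For $\ResQ$, use the same induction. The line $\bigvee_{|v|\le\|P\|}(P-v=0)$ is derived in $2^{O(d_0)}$ steps by adding one signed monomial at a time. Its disjuncts are then removed one by one, by running the refutation of $\mathcal A\cup\{P-v=0\}$ with the remaining disjuncts carried along. Violations of (R1) and (R2) are refuted directly. Consider a violation $\sum_{l\in J}l=v\le0$ of (R3). Each disjunct $1-l=0$ of $J$ makes the sum of the other literals a negative constant. This contradicts the line listing the nonnegative values of that sum, which is derived as above. The total is $2^{O(d_0^2)}$ lines.

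Choosing $C$ large enough proves the theorem.
\end{proof}

\section{Prime moduli and the degree--size relation}\label{sec:prime}
In this section $m=p$ is prime, and Section~\ref{sec:approx} is applied with the same $p$. The $e$ coordinates of $g_{A,u}$ are $\F_p$-linear in the values of the arguments of $A$. Testing whether they all vanish multiplies the degree by at most $e(p-1)$. By induction on depth, the indicator of any value of any variable in $z^\sigma(x)$ is a predicate of degree at most
\[
 \Delta=(e(p-1))^{\ell+1}=O(k^{\ell+1}).
\]

\begin{lemma}\label{lem:valid}
Let $\deg f_1+\dots+\deg f_j\le r$. In $\Res(\PC_r/\F_p)$, the line $\bigvee_i(f_i=0)$ follows from $f_1\cdots f_j=0$ in $j\,n^{O(r)}$ steps. If this line is true on the whole cube, it has a derivation of that length from the axioms alone.
\end{lemma}

\begin{proof}
For a monomial $\mu$, the line $(\mu=0)\vee(\mu-1=0)$ follows by induction on its degree. Adding monomials one at a time gives $\bigvee_{a\in\F_p}(f-a=0)$ in $n^{O(r)}$ steps, for any $f$ of degree at most $r$.

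Suppose we have $A\vee(fg=0)$. For each $a\ne0$, multiply the disjunct $f-a=0$ by $g$ and combine it with $fg=0$ to obtain $g=0$. This yields $A\vee(f=0)\vee(g=0)$, and repeating proves the first assertion. If the line is true on the cube, then $f_1\cdots f_j=\sum_ig_i(x_i^2-x_i)$ with all terms of degree at most $r$, so $f_1\cdots f_j=0$ is derivable.
\end{proof}

We treat a predicate $E$ as a propositional atom, writing its positive literal as $1-E=0$ and its negative literal as $E=0$. A resolution step on $E$ is simulated by adding these equations and deleting $1=0$.

\begin{lemma}\label{lem:php}
Let $E_{ij}$ be predicates of degree at most $d$, and let $\kappa$ be as in Theorem~\ref{thm:mpw}. The clauses of $\mathrm{PHP}^{2M}_M$ with $E_{ij}$ in place of $y_{ij}$ have a $\Res(\PC_{2\kappa d}/\F_p)$ refutation of size $n^{O(\kappa d)}$.
\end{lemma}

\begin{proof}
In the refutation of Theorem~\ref{thm:mpw}, replace the variable of each conjunction by the predicate computing that conjunction, of degree at most $\kappa d$. The defining clauses become true on the cube, so Lemma~\ref{lem:valid} derives them.
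\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
(a) For a seed $\sigma$ and a hole $j$, let $E_{\sigma j}$ be the predicate ``$\sigma$ errs at $(A,u)$'' if $j$ is the hole of $(\sigma,A,u)$, and $0$ otherwise. It has degree at most $2\Delta$. By Lemmas~\ref{lem:compress}(b) and~\ref{lem:valid}, the clauses $\neg E_{\sigma j}\vee\neg E_{\sigma'j}$ are derivable.

Fix $\sigma$. For a node $v$ of $\mathcal T$, let $\varphi_v$ be the predicate saying that $x$ and $z^\sigma(x)$ agree with the values recorded on the path to $v$. It has degree $O(k\Delta)$. The following clauses have constant width and are true on the cube:
\begin{itemize}[nosep]
\item $\varphi_v$, for the root $v$;
\item $\neg\varphi_v\vee\bigvee_{v'}\varphi_{v'}$, for a variable node $v$ with children $v'$;
\item $\neg\varphi_v\vee\neg l\vee\varphi_{v'}$, for a clause node $v$ and its child $v'$ belonging to the literal $l$;
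\item either $\neg\varphi_v$ or some $\neg\varphi_v\vee E_{\sigma j}$, for a leaf $v$, by Lemma~\ref{lem:compress}(a).
\end{itemize}
Derive them by Lemma~\ref{lem:valid}. Resolving up the tree, and using the clauses of $F$ at clause nodes, gives $\bigvee_jE_{\sigma j}$ in $S^{O(1)}$ further steps.

Keep $2|\mathcal H|$ of the seeds and apply Lemma~\ref{lem:php}. Since $\log|\Omega|=O(k^2)$, the degree is $r=O(k^{\ell+1+2c_0})$ and the size is $S^{O(r)}$.

(b) In the refutation from (a), replace each polynomial $f$ by its multilinearization $\overline f$, read as an affine form in the variables of $F^{(r)}$. Only the multiplication rule needs repair. If $f$ is a monomial of degree less than $r$, the lines
\[
 (x_i-1=0)\vee(\overline{x_if}=0),\qquad (x_i=0)\vee(\overline{x_if}-\overline f=0)
\]
are implied by clauses \eqref{eq:lift} on at most $r+2$ variables. So they have derivations of size $2^{O(r)}$ by exhaustive case analysis \cite[Fact~7.1]{Pan26}. Linear combinations give the same two lines for every $f$ of degree less than $r$. Together with $A\vee(\overline f=0)$ they yield $A\vee(\overline{x_if}=0)$. A general product $fg$ of degree at most $r$ is a linear combination of $n^{O(r)}$ iterated products of this kind.
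\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pd}]
(a) Given $\sigma$ and $x$, walk down $\mathcal T$ according to $z^\sigma(x)$. At a clause node follow the first true literal, and stop if there is none. Let $\psi_v$ be the predicate that the walk reaches $v$. Let $E_{\sigma j}$ be the sum of $\psi_v$ over the leaves labelled with (G4) at a site $(A,u)$ such that $(\sigma,A,u)$ has hole $j$. The walk reaches at most one leaf, so $E_{\sigma j}$ is a predicate. Its degree is at most $w(F)+O(k\Delta)$.

By Lemma~\ref{lem:compress}(b), $E_{\sigma j}E_{\sigma'j}$ vanishes on the cube for $\sigma\ne\sigma'$. By Lemma~\ref{lem:compress}(a), the walk never reaches a leaf labelled with (G1)--(G3). Hence on the cube
\[
 1-\sum_jE_{\sigma j}=\sum_v\psi_v\,Q_{J(v)},
\]
where $v$ ranges over the clause nodes and $J(v)$ is the clause at $v$. Each term on the right has degree at most $w(F)+O(k\Delta)$. Keeping $2|\mathcal H|$ seeds, we obtain \eqref{eq:pd} with degree parameter $w(F)+O(k^{\ell+2})$.

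(b) Resolution over polynomials simulates PC line by line, so it derives each polynomial in \eqref{eq:pd} as an equation in $n^{O(d)}$ steps. Lemma~\ref{lem:valid} splits $E_{ij}E_{i'j}=0$ into the clause $\neg E_{ij}\vee\neg E_{i'j}$. It also supplies the lines $(E_{ij}=0)\vee(1-E_{ij}=0)$. Subtracting their first disjuncts from $\sum_jE_{ij}-1=0$ leaves $\bigvee_jE_{ij}$. Now apply Lemma~\ref{lem:php}, with $\kappa=d^{O(1)}$, and Fact~\ref{fact:converse}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Growth of the Hilbert function}
Fix $D$. Let $\V_K$ be the space of polynomials over $\F_p$ of degree at most $K$, and put $h_K=\dim\V_K/(\V_K\cap\C_D)$. Pang \cite{Pan26} measures approximation errors by ranks in these quotients. In terms of the pigeonhole degree, that method becomes a single dimension count: short proofs force $h_K$ to grow quickly everywhere.

\begin{corollary}\label{cor:hilbert}
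Suppose $h_{K+b}<2h_K$ for some $K$ and $b$ with $K+2b\le D$ and $b\ge2w(F)$. If $F$ has a depth-$\ell$ $\AC[p]$-Frege refutation of size at most $S$, then $\log S=\Omega(b^{1/(\ell+2)})$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:pd}(a), it suffices to show that $d=\pd_p(F)$ exceeds $b$. Suppose not, and consider the linear map
\[
 (f_i)_{i\in[2M]}\longmapsto\Bigl(\sum_iE_{ij}f_i\Bigr)_{j\in[M]}
\]
from $\V_K^{2M}$ to $\V_{K+b}^M$, with both sides taken modulo $\C_D$. Multiply the $j$th coordinate of the image by $E_{ij}$ and sum over $j$. By \eqref{eq:pd} and $E_{ij}^2\equiv E_{ij}$, the result is $f_i$ modulo $\C_D$. All degrees involved are at most $K+2b\le D$. So the map is injective and $2Mh_K\le Mh_{K+b}$, a contradiction.
\end{proof}

PC degree near $n/2$ is one way to obtain such an interval of slow growth, because $h_K/\sum_{i\le K}\binom ni$ is nonincreasing \cite[Lemma~4.1]{Pan26}. Corollary~\ref{cor:hilbert} allows the interval to lie anywhere below $D$.

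\subsection{The degree must be at least logarithmic}
Take the functional pigeonhole formula on a bounded-degree boundary expander with $2N$ pigeons and $N$ holes. It has $n=\Theta(N)$ variables, constant width, and PC degree $\Omega(n)$ \cite{MN15}. By \cite[Theorem~1.1]{Pan26}, it requires size $\exp(n^{\Omega(1)})$ in $\Res(\PC_r/\F_p)$ for $r\le\varepsilon\log n$, where $\varepsilon>0$ is a small constant. By Theorem~\ref{thm:mpw}, it has constant-depth Frege refutations of quasipolynomial size. So the degree in Theorem~\ref{thm:prime}(a) cannot be lowered to $\varepsilon\log n$ while keeping the size quasipolynomial.

\subsection{Proof search}
A proof system is \emph{weakly automatable in quasipolynomial time} if satisfiable formulas $F$ can be distinguished from those with size-$S$ refutations in time quasipolynomial in $|F|+S$. The lift $F^{(d)}$ is satisfiable exactly when $F$ is, and it can be written down in time $|F|^{O(1)}n^{O(d)}$. So Theorems~\ref{thm:cp} and~\ref{thm:prime}(b) are effective simulations in the sense of \cite{PS10}, with quasipolynomial overhead. Together with Fact~\ref{fact:converse}, they give the following.

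\begin{corollary}
If cutting planes is weakly automatable in quasipolynomial time, then so is depth-$\ell$ $\AC[m]$-Frege for all $m$ and $\ell$. The system $\Res(\oplus_p)$ is weakly automatable in quasipolynomial time if and only if depth-$\ell$ $\AC[p]$-Frege is, for every $\ell$.
\end{corollary}

\section{Conclusions}\label{sec:concl}
The lower-bound problem for $\ACC$-Frege reduces to a question that mentions neither gates nor moduli. By Proposition~\ref{prop:game}, it suffices to find an unsatisfiable CNF family on which an Adversary survives polylogarithmically many questions about low-degree integer polynomials under rules (R1)--(R3). Theorem~\ref{thm:cp} also bears on the question about characteristic zero raised in \cite{Pan26}. A super-quasipolynomial lower bound for $\ResQ$, or for cutting planes, that survives all lifts of polylogarithmic degree is already a lower bound for $\ACC$-Frege.

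\paragraph{Open problems.}
The main problem is to construct such an Adversary. Lower bounds for $\ResQ$ on CNFs that are not lifts may be easier, and our results leave that question open. For prime moduli, Theorem~\ref{thm:pd} shows that random $3$-CNFs lack quasipolynomial $\AC[p]$-Frege refutations exactly when their pigeonhole degree is not polylogarithmic. What is that degree? Finally, the refutations of Section~\ref{sec:cp} may have very large coefficients. Does Theorem~\ref{thm:cp} hold for cutting planes with coefficients written in unary?

\end{document}
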